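\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Su}{\mathcal S}
\newcommand{\n}{\mathfrak n}
\newcommand{\hW}{\widehat W}
\newcommand{\tB}{\widetilde B}
\newcommand{\lmod}{\text{-}\mathsf{mod}}
\newcommand{\lqgr}{\text{-}\mathsf{qgr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Cherednik algebras and Hilbert schemes at all parameters}
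\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be the spherical double affine Hecke algebra of $GL_n$, or its trigonometric or rational degeneration, over any field and with any parameters. We construct a $\Z$-algebra $B$ with $B_{00}=U$ that deforms the homogeneous coordinate ring of the Hilbert scheme of $n$ points on a surface. We determine exactly when the global section functor $B\lqgr\to U\lmod$ is exact, when it is a derived equivalence, and when it is an equivalence. Roots of unity of small order and fields of characteristic $p\le n$ are included. The rational case over $\C$ contains the theorem of Gordon and Stafford.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Gordon and Stafford \cite[Theorem~1.4]{GS} attached to the spherical rational Cherednik algebra $U_c$ of type $A$ a filtered $\Z$-algebra $B$ with two properties: $B\lqgr$ is equivalent to $U_c\lmod$, and $\gr B\lqgr$ is equivalent to the category of coherent sheaves on the Hilbert scheme. They work over $\C$, and they exclude the half-integers and certain negative rational values of $c$. In this paper we prove such a theorem for the double affine Hecke algebra of $GL_n$ and its degenerations, over an arbitrary field, with necessary and sufficient conditions on the parameters.

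\subsection{}
The rational case over $\C$ is now well understood. The restriction on half-integers was removed in \cite{BE,GGS}, a microlocal version is given in \cite{KR}, and exact localization theorems for quiver varieties of affine type $A$ are proved in \cite{Lo}. There are also $\Z$-algebras for the trigonometric algebra \cite{GKO} and for other Weyl groups \cite{Ki}, and related elliptic deformations \cite{Ra}.

Less is known when there is no filtration to work with, or when the centre is large. Derived localization was proved in \cite{BFG} for the rational algebra in large characteristic, and in \cite{VV} for the double affine Hecke algebra when $q$ is a root of unity of large order. The case $q=1$ is studied in \cite{Ob}. We know of no earlier exact localization criterion for the double affine Hecke algebra.

\subsection{}\label{setting}
Fix a field $k$ and $n\ge2$. Let $\G$ be $\G_m$ or $\G_a$, and let $q,t\in\G(k)$. We write the group law multiplicatively in both cases. Thus for $\G_a$, where the parameters are usually called $\hbar$ and $c$, the equation $q^rt^m=1$ means $r\hbar+mc=0$. For $g\in\G$ put
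\[
\langle g\rangle=g-1,\quad [n]_g!=\prod_{m=1}^n(1+g+\dots+g^{m-1})\quad\text{for }\G_m;\qquad
\langle g\rangle=g,\quad [n]_g!=n!\quad\text{for }\G_a .
\]
Each group gives two algebras $H$ and two smooth surfaces $\Su$. In the \emph{unframed} case $\Su=\G\times\G_m$, and in the \emph{framed} case $\Su=\{(x,T,T')\in\G\times\mathbb A^2: TT'=\langle x\rangle\}$.
\begin{center}
\begin{tabular}{llll}
$\G_m$&unframed&double affine Hecke algebra&$\Su=\G_m^2$\\
$\G_m$&framed&its cyclotomic version of level one \cite{BEF}&$\Su=\{1+TT'\ne0\}$\\
$\G_a$&unframed&trigonometric Cherednik algebra&$\Su=\mathbb A^1\times\G_m$\\
$\G_a$&framed&rational Cherednik algebra&$\Su=\mathbb A^2$
\end{tabular}
\end{center}
The spherical algebra $U=U_{q,t}$ is defined in \eqref{Bdef}. If $[n]_t!\ne0$, so that $H$ has a symmetrizing idempotent $\mathbf e$, then $U=\mathbf eH\mathbf e$.

The following real numbers will be called \emph{singular levels}:
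\begin{itemize}
\item the fractions $r/m$ with $2\le m\le n$, $m\nmid r$ and $q^rt^m=1$;
\item the integers $i$ with $[n]_{q^it}!=0$.
\end{itemize}
For a $\Z$-algebra $B=\bigoplus_{i\ge j\ge0}B_{ij}$, let $B\lqgr$ be the category of noetherian graded modules modulo the bounded ones, as in \cite[Section~5]{GS}. Write $\OO_j$ for the image there of $\bigoplus_iB_{ij}$, and put $\Gamma=\Hom(\OO_0,-)$.

\subsection{Main Theorem}\label{main}
{\it In each of the four cases, and for all $k$, $q$ and $t$, there is a noetherian $\Z$-algebra $B$, with $B_{ii}=U_{q,q^it}$ and generated over these by the shift bimodules $B_{i+1,i}$, such that:
\begin{enumerate}
\item $B$ is a fibre of a flat family over the parameter space $\G^2_\Z$, and the fibre over $k$ at $q=t=1$ has $B\lqgr\simeq\Coh\Hilb^n\Su$.
\item There is an explicit noetherian algebra $A$, with an idempotent $e$ such that $eAe=U$, and an equivalence $D^b(B\lqgr)\simeq D^b(A\lmod)$ under which $R\Gamma$ becomes $M\mapsto eM$.
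\item $\Gamma$ is exact if and only if there is no singular level $\ge1$.
\item $R\Gamma:D^b(B\lqgr)\to D^b(U\lmod)$ is an equivalence if and only if there is no singular level in $(0,1)$; that is, if and only if $q^rt^m\ne1$ whenever $0<r<m\le n$.
\item $\Gamma:B\lqgr\to U\lmod$ is an equivalence if and only if there is no positive singular level.
\end{enumerate}}

\subsection{}
For $\G_a$ the family is graded, so each $B$ is filtered, and $\gr B$ is the fibre at $q=t=1$. Take the rational algebra over $\C$ with $\hbar=1$. The condition in (5) then says that $c$ is not a negative non-integral rational number with denominator at most $n$. This recovers the theorem of \cite{GS}, in its $\mathfrak{gl}_n$ form and with the known sharp range.

Here are two examples for the double affine Hecke algebra. If $q$ has finite order $\ell$ and $t=1$, then $R\Gamma$ is an equivalence exactly when $\ell\ge n$. If $q$ has infinite order and $k$ has characteristic $p\le n$, then $\Gamma$ is an equivalence for $t=1$, although $H$ has no symmetrizer, while for $t=q^{-1}$ it is only a derived equivalence. We do not treat other root systems or the elliptic case.

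\subsection{}
We place all the $B_{ij}$ inside one category, whose objects are the chambers of a real hyperplane arrangement. For $\G_a$ this is Webster's extension \cite{We1,We2} of the Coulomb branch algebra of \cite{BFN}. The idea of studying its weight modules through the relations of Khovanov--Lauda--Rouquier algebras \cite{KL} is also his. Derived equivalences given by translation bimodules appear in \cite{BPW,We2,Li}. We prove the ones we need by a cellular resolution, in the spirit of \cite{BS,HLS}.

The main difficulty is to prove that $AeA=A$ in the range given in (4). We show that the weight multiplicities of an $A$-module form a function on configurations of $n$ points, lying on lines or circles, which satisfies the Serre relations. We then show that such a function is determined by its values at lattice points. This is linear algebra over $\mathbb Q$, so the characteristic of $k$ plays no role in it.

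\subsection{}
Section~\ref{s-cat} defines the category and proves part (1) of the theorem. Section~\ref{s-cross} gives the derived equivalences between levels. Section~\ref{s-dim} introduces dimension functions, and Section~\ref{s-mor} uses them to decide when the relevant idempotents are full. The proof of the theorem is completed in Section~\ref{s-main}.

\section{The Cherednik category}\label{s-cat}

\subsection{Walls}\label{walls}
In this section $k$ may be any noetherian domain. Let $R=k[\G^n]$, with coordinates $x_a$, let $W=\mathfrak S_n$ and let $\hW=W\ltimes\Z^n$. This group acts on $\R^n\times\R$ and on $\G^n$, with $\lambda\in\Z^n$ acting by $(\eta,\phi)\mapsto(\eta+\lambda,\phi)$ and $x\mapsto q^{-\lambda}x$. We call $\phi$ the \emph{level}. Fix an irrational $\theta\in(0,1)$. The \emph{walls} are the hyperplanes $h=0$ below, where $a\ne b$ and $m\in\Z$. Each comes with a form $z_h\in R$:
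\[
\begin{array}{lll}
\text{root walls}&h=\eta_a-\eta_b-m,&z_h=\langle q^mx_a/x_b\rangle,\\
\text{matter walls}&h=\eta_a-\eta_b-\phi-m,&z_h=\langle q^mx_a/tx_b\rangle,\\
\text{frame walls}&h=\eta_a-\theta-m,&z_h=\langle q^mx_a\rangle.
\end{array}
\]
In the unframed case we keep the frame walls but set $z_h=1$ for them. The assignment $h\mapsto z_h$ is $\hW$-equivariant. Shifting the level by $1$ has the effect of replacing $t$ by $qt$.

The chambers are bounded, and $\hW$ permutes them freely. A chamber is defined by strict bounds on the differences of $\eta_1,\dots,\eta_n,\theta$. Such a system is solvable unless the inequalities along some simple cycle add up to a contradiction, and a simple cycle involves at most $n$ matter walls. Hence the levels met by a chamber form an open interval with endpoints in $\frac1{n!}\Z$. We call the elements of $\frac1{n!}\Z$ \emph{critical}.

\subsection{}\label{catdef}
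Let $K$ be $R$ with the forms of the root walls inverted. The category $\A$ has the chambers as objects, and its spaces of morphisms $\A(C,C')\subset K\rtimes\hW$ are generated by the following elements:
\begin{itemize}
\item $R\subset\A(C,C)$, and $w\in\A(C,wC)$ for $w\in\hW$;
\item $z_h\in\A(C,C')$ and $1\in\A(C',C)$, if $C,C'$ are adjacent across a matter or frame wall and $h(C)>0$;
\item $z_h^{-1}(1-s_h)\in\A(C,C')$, if $C,C'$ are adjacent across a root wall with reflection $s_h$ and $h(C)>0$.
\end{itemize}
In the last case $\A(C,C')$ also contains $1$, so $C$ and $C'$ are isomorphic by a map commuting with $R$. All the generators preserve $R$. This gives the \emph{polynomial module}, whose value at every chamber is $R$.

A generic path $\gamma$ determines a product $\psi_\gamma$ of wall-crossing generators. When we expand it, choosing the term $s_h$ in a factor $1-s_h$ amounts to reflecting the rest of the path. Thus
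\begin{equation}\label{fold}
\psi_\gamma=\sum_\beta w_\beta c_\beta ,
\end{equation}
where $\beta$ runs over the foldings of $\gamma$ along root walls. The path $\beta$ goes from $\gamma(0)$ to $w_\beta^{-1}\gamma(1)$. The coefficient $c_\beta\in K$ has a factor $z_h$ each time $\beta$ crosses a matter or frame wall with $h$ decreasing, and a unit multiple of $z_h^{-1}$ each time it meets a root wall. We say that $\sum wf_w\in\A(C,C')$ \emph{occurs at} $w^{-1}C'$ if $f_w\ne0$.

The \emph{distance} between two chambers is the number of walls separating them. For each pair $C,E$ choose a \emph{minimal} path from $C$ to $E$, meaning one that crosses no wall twice, and let $\psi_{EC}$ be its operator. It occurs at $E$ with coefficient
\[
\zeta(C,E)=\prod_{h(C)>0>h(E)}z_h^{\pm1},
\]
the exponent being $-1$ for root walls. Otherwise it occurs only at chambers closer to $C$.

\subsection{}\label{basis}
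\begin{lem}
The elements $w\psi_{w^{-1}C',C}$, for $w\in\hW$, form a basis of the right $R$-module $\A(C,C')$. In particular, $\A$ is flat over $k$ and commutes with base change.

If $\A$ is filtered by distance, then in $\gr\A$ the $\psi$'s commute with $R$. Moreover $\psi_{DE}\psi_{EC}=\psi_{DC}$ there, unless some wall separates $E$ from both $C$ and $D$, in which case the product is zero.
\end{lem}

\begin{proof}
Independence follows from triangularity. To prove spanning we may take $k=\Z[\G^2]$, with $q,t$ indeterminates, so that the forms of distinct walls are coprime. Let $E=w^{-1}C'$ be a chamber furthest from $C$ at which $f\in\A(C,C')$ occurs. By \eqref{fold}, $f_w$ is divisible by the numerator of $\zeta(C,E)$.

Reflecting a chamber in a root wall that does not separate it from $C$ increases its distance from $C$. So $w$ is maximal in the support of $f$ for the Bruhat order. Now $f$ lies in the affine nil-Hecke ring, whose Demazure basis is triangular for that order, with leading coefficients the inverse products of the forms of the separating root walls \cite{KK}. Hence $f_w\in\zeta(C,E)R$. Subtract a multiple of $w\psi_{EC}$ and continue by induction. The description of $\gr\A$ follows from \eqref{fold}.
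\end{proof}

\subsection{The $\Z$-algebra}\label{zalg}
Let $\xi\in\R^n$ be small and strictly decreasing, and let $C_i$ be the chamber containing $(\xi,i+\frac12)$. It meets every level in $(i,i+1)$. The ring $\A(C_i,C_i)$ contains the nil-Hecke algebra $\N=\End_{R^W}(R)$, which is a matrix algebra over $R^W$. Put
\[
\delta=\prod_{a<b}(x_a-x_b),\qquad \partial_0=\delta^{-1}\sum_{w\in W}\operatorname{sgn}(w)w,\qquad e=\partial_0\,x_1^{n-1}x_2^{n-2}\cdots x_{n-1}.
\]
Then $e$ is a full idempotent of $\N$ with image $R^W$. Define
\begin{equation}\label{Bdef}
B_{ij}=e\,\A(C_j,C_i)\,e,\qquad U=B_{00}.
\end{equation}
These are spaces of $W$-invariant difference operators. By Lemma~\ref{basis} they are flat and commute with base change. For a chamber $E$, let $E^{(i)}$ be its translate by $i$ levels.

\begin{lem}
{\rm(1)} For $i>j$ we have $B_{ij}=B_{i,i-1}B_{i-1,j}$.

{\rm(2)} For all chambers $C,E$, the graded module $\bigoplus_{i\ge0}\A(C,E^{(i)})$ over $\bigoplus_{i\ge j\ge0}\A(E^{(j)},E^{(i)})$ is noetherian.
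\end{lem}

\begin{proof}
(1) Compare \cite{GKO}. Let $d=i-j\ge2$. It suffices to join $(\xi,j+\frac12)$ to any point $(\lambda+\xi',i+\frac12)$, with $\lambda\in\Z^n$ and $\xi'$ small, by a minimal path through a conjugate of $C_{i-1}$. Put $\lambda'_a=\lfloor\lambda_a/d\rfloor$ and $\lambda''=\lambda-\lambda'$, and go through $(\lambda''+\xi'',i-\frac12)$.

Both $\lambda'_a$ and $\lambda''_a$ are nondecreasing functions of $\lambda_a$ that vanish at $0$. They increase by $1$ and $d-1$ respectively when $\lambda_a$ increases by $d$. So no matter or frame wall is crossed twice. The same holds for the root walls if $\xi''$ is a small positive multiple of $N(\lambda'-\lambda'')+\xi+\xi'$ with $N\gg0$.

(2) Order the conjugates $wE^{(i)}$ by their distance from $C$, then by the image of $w$ in $W$, and then lexicographically by the translation part of $w$. Each nonzero homogeneous element has a leading chamber $D$, and a leading coefficient in $R$ with respect to the basis above.

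Write $D\preceq D'$ if $D'$ is a translate of $D$ by an element of $\Z^n\times\Z_{\ge0}$ and every wall separating $C$ from $D$ separates $C$ from $D'$. In that case, left multiplication by a conjugate of $\psi_{D'D}$ changes the leading chamber from $D$ to $D'$ and preserves the leading coefficient. There are finitely many parallel classes of walls, so $\preceq$ is a well-quasi-order by Dickson's lemma. As $R$ is noetherian, the usual proof of the Hilbert basis theorem applies.
\end{proof}

\subsection{The Cherednik algebra}\label{H}
The chambers meeting level $0$ are all conjugate to the chamber $X$ containing $(\xi,0)$. Put $H=\A(X,X)$, and
\[
\delta_t=\prod_{a<b}(x_a-tx_b),\qquad \delta'_t=\prod_{a>b}(x_a-tx_b).
\]
Minimal paths between conjugates of $X$ can be taken close to level $0$. Hence $H$ is generated by $R$, by the Demazure--Lusztig operators
\[
\frac{x_{a+1}-tx_a}{x_a-x_{a+1}}\,(1-s_a),
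\]
and by the two operators for crossing a frame wall. The latter are the affine rotation and its inverse, one of them multiplied by a frame form. This is the difference-reflection presentation of the algebra listed in \eqref{setting}; see \cite{Ch,BEF,We3}. In the rational case the $x_a$ are the Dunkl--Opdam operators.

Up to units, $\psi_{C_0X}=\delta_t$ and $\psi_{XC_{-1}}=\delta'_t$, while $\psi_{XC_0}=1$. A conjugate of $X$ is joined to $C_0$ by a minimal path which moves towards the origin near level $0$ until it reaches $uX$ for some $u\in W$, then passes to $uC_0$, and then to $C_0$. The same holds for $C_{-1}$, and every generic path from a conjugate of $C_{-1}$ to $C_0$ meets a conjugate of $X$. Therefore
\begin{equation}\label{viaX}
\A(X,C_0)=\N\delta_tH,\qquad \A(C_{-1},C_0)=\N\delta_tH\delta'_t\N .
\end{equation}
Since $\partial_0(\delta_t)=[n]_t!$, the morphism $[n]_t!\,e$ factors through $X$. When $[n]_t!$ is invertible it follows that $U\cong\mathbf eH\mathbf e$, where $\mathbf e=\partial_0\delta_t/[n]_t!$ is the symmetrizer.

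\subsection{Proof of Theorem~\ref{main}(1)}
Only the fibre at $q=t=1$ remains to be described. There $H=O\rtimes W$, where $O=k[\Su^n]$. Let $I\subset O$ be the image of $\sum\operatorname{sgn}(w)w$. By \eqref{viaX}, $B_{i+1,i}=\partial_0(\delta^2O)=\delta I$. Hence $B_{ij}=(\delta I)^{i-j}$ for $i>j$, by Lemma~\ref{zalg}(1).

Over $\mathbb Q$ we have $B_{ii}=O^W$, by \eqref{H}. Over $\Z$ both sides are saturated subgroups of $K\rtimes\Z^n$ that commute with base change. So $B_{ii}=O^W$ over every $k$.

Thus $B$ is the $\Z$-algebra of the graded ring $\bigoplus_{d\ge0} I^d$, where $I^0=O^W$. The Proj of this ring is the blow-up of $\Su^n/W$ along the ideal of norms $I^2$. For a smooth surface, that blow-up is $\Hilb^n\Su$. This is due to Haiman \cite{Ha} for the plane in characteristic zero, and to Ekedahl and Skjelnes \cite{ES} in general. \qed

\section{Derived equivalences}\label{s-cross}

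\subsection{}
For an interval $J$, let $\A_J$ be the full subcategory on the chambers that meet a level in $J$. Straight paths show that it is generated by the generators of $\A$ belonging to it.

For irrational $\phi$, finitely many $\hW$-orbits of chambers meet level $\phi$. Let $A_\phi=\bigoplus\A(C,C')$, summed over representatives of these orbits. This algebra is left noetherian by Lemma~\ref{zalg}(2). For irrational $\phi\le\phi'$, the morphisms from level $\phi$ to level $\phi'$ form an $(A_{\phi'},A_\phi)$-bimodule $A_{\phi'\phi}$.

\subsection{}\label{tilt}
\begin{prop}
Let $\phi\le\phi'\le\phi''$ be irrational.

{\rm(1)} The bimodule $A_{\phi'\phi}$ has projective dimension at most $n$ on each side, and $A_{\phi''\phi'}\otimes^LA_{\phi'\phi}=A_{\phi''\phi}$.

{\rm(2)} The functor $A_{\phi'\phi}\otimes^L-$ is an equivalence $D^b(A_\phi\lmod)\to D^b(A_{\phi'}\lmod)$.
\end{prop}

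\begin{proof}
Take one variable $u_h$ for each wall. Let $\M$ be the category on the chambers in which each $\M(C,E)$ is free of rank one over $\Z[u_h]$, and composition of generators multiplies by $u_h$ for each wall crossed twice. By Lemma~\ref{basis},
\[
\gr\A(C,D)=\bigoplus_{w\in\hW}\M(C,w^{-1}D)\otimes R,\qquad\text{where }u_h\mapsto0 .
\]
Bounded exact complexes of free modules stay exact under this base change. Our filtrations are exhaustive and bounded below. So free resolutions lift from $\gr\A$ to $\A$, and exactness can be checked on associated graded complexes. It therefore suffices to construct resolutions over $\M$.

(1) Let $C$ meet level $\phi<\phi'$, and choose the sign of each $h$ so that $h(C)>0$. The walls cut the hyperplane of level $\phi'$ into relatively open cells $F$. Let $E(F)$ be the chamber separated from $C$ by exactly those walls for which $h\le0$ on $F$. It is reached from $F$ by a small step away from $C$, and it meets level $\phi'$. With the usual incidence signs we get a complex
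\begin{equation}\label{cell}
0\to P_n\to\dots\to P_0\to\M(C,-)\to0,\qquad P_j=\bigoplus_{\operatorname{codim}F=j}\M(E(F),-).
\end{equation}
Evaluate it at a chamber $D$ that meets a level $\ge\phi'$, and regard each summand as a monomial ideal in $\M(C,D)$. Fix a monomial. Let $\Sigma$ be the set of walls that do not separate $C$ from $D$ and whose variable does not divide the monomial. The monomial belongs to the summand of $F$ if and only if $h>0$ on $F$ for all $h\in\Sigma$.

These inequalities define an open convex set containing $C$ and $D$, which therefore meets level $\phi'$. The compactly supported cohomology of that intersection is $\Z$, in degree $n$. So \eqref{cell} is exact at $D$. This proves the assertions for left modules. For right modules, reverse the arrows and the direction of $\phi$.

(2) By (1) we may assume that there is only one critical level $\phi_0$ between $\phi$ and $\phi'$. Put $Q=A_{\phi'\phi}$. We claim that $Q$ is perfect over $A_{\phi'}$, with $R\End(Q)=A_\phi$.

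A chamber $C$ meeting both levels contributes a projective summand, for which there is nothing to prove. Otherwise $\overline C$ contains a point $v$ of level $\phi_0$. Form \eqref{cell} using only the walls through $v$, taking for $E(F)$ the corresponding chamber adjacent to $v$. This chamber reaches above $\phi_0$, so it meets level $\phi'$. The same argument now gives a resolution with finitely many summands.

For $C'$ meeting level $\phi$, we must show that the dual complex
\[
0\to\M(C',C)\to\bigoplus_{\operatorname{codim}F=0}\M(C',E(F))\to\bigoplus_{\operatorname{codim}F=1}\M(C',E(F))\to\cdots
\]
is exact. Regard its summands as fractional monomial ideals containing $\M(C',C)$. Fix a Laurent monomial that occurs in one of them, and let $\Sigma$ be the set of walls whose variable has exponent $-1$. These walls pass through $v$ and separate $C'$ from $C$. The monomial belongs to the summand of $F$ if and only if $F$ lies in the closed polyhedron $\Pi$, of level $\phi'$, on which $h\le0$ for all $h\in\Sigma$.

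So we are computing the Borel--Moore homology of $\Pi$. If $\Sigma$ is empty, this is $\Z$ and it cancels the first term. Otherwise, a segment from $\Pi$ to a point of $C'$ of level $\phi$ meets level $\phi_0$ at a point $v+v'$ where every $h\in\Sigma$ is negative. Every $h\in\Sigma$ then decreases strictly in the horizontal direction $v'$. Hence $\Pi$ is homeomorphic to a closed half-space, and its Borel--Moore homology vanishes. This proves the claim.

By symmetry, $Q$ is perfect as a right module, with derived endomorphism ring $A_{\phi'}$. So $A_{\phi'}$ lies in the thick subcategory generated by the left module $Q$. Thus $Q$ is a tilting module, and (2) follows from \cite{Ri}.
\end{proof}

\subsection{}\label{common}
Suppose that $\phi_0$ is the only critical level between $\phi$ and $\phi'$. Write $A=A_\phi$, $A'=A_{\phi'}$ and $Q=A_{\phi'\phi}$. The chambers meeting level $\phi_0$ meet both $\phi$ and $\phi'$. Let $\varepsilon$ be the corresponding idempotent in either algebra.

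\begin{lem}
We have $A\varepsilon A=A$ if and only if $A'\varepsilon A'=A'$, and in that case $Q$ gives a Morita equivalence. Otherwise there are nonzero finitely generated modules $N$ over $A$ and $N'$ over $A'$ such that $Q\otimes_AN=0$ and $\Hom_{A'}(A_{\phi'\psi},N')=0$ for all irrational $\psi<\phi_0$.
\end{lem}

\begin{proof}
If $A\varepsilon A=A$, then $Q$ is a summand of a sum of copies of $A'\varepsilon$. Since $Q$ is tilting, this forces $A'\varepsilon A'=A'$. The converse is symmetric, and $Q$ is then the usual Morita bimodule. Otherwise take $N$ and $N'$ killed by $\varepsilon$. They have the stated properties because a generic path from below $\phi_0$ to above $\phi_0$ passes through a chamber meeting $\phi_0$.
\end{proof}

In the first case we say that the crossing of $\phi_0$ is \emph{Morita}.

\section{Dimension functions}\label{s-dim}

\subsection{}
Whether an ideal is proper does not change under field extension. So in Sections~\ref{s-dim} and~\ref{s-mor} we take $k$ to be algebraically closed and uncountable. Consider the abelian Lie group
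\[
Y=(\R\times\G(k))/\Z(1,q^{-1}),
\]
written additively, with $\G(k)$ discrete. Its components are lines if $q$ has infinite order, and circles otherwise. We write $u$ for the image of $(u,1)$, and call the images of the elements $(0,g)$ \emph{lattice points}. Put $\tau_\phi=(\phi,t)$ and $o=(\theta,1)$.

Note that $m\tau_\phi=0$ if and only if $r=m\phi$ is an integer and $q^rt^m=1$. Thus $\phi$ is singular if and only if $\tau_\phi$ has order between $2$ and $n$, or $\tau_\phi=0$ and $n!=0$ in $k$.

\subsection{}\label{exist}
A \emph{weight module} is a module $M$ for which each $M(C)$ is the direct sum of finite dimensional generalized $R$-eigenspaces $M(C)_\omega$, with $\omega\in\G(k)^n$.

\begin{lem}
Let $J$ be an interval, bounded if $q$ has finite order. Every proper ideal $I$ of $\A_J$ annihilates a nonzero weight module.
\end{lem}

\begin{proof}
If $q$ has finite order, then $K\rtimes\hW$ is a finite module over a commutative subring. So $\A_J$ is equivalent to a finitely generated PI algebra, and the simple modules of such an algebra are finite dimensional \cite[13.10.3]{MR}.

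Otherwise choose $C$ with $1_C\notin I$, and a zero $\omega$ of $I(C,C)\cap R$. The stabilizer of $\omega$ in $\hW$ is finite. By Lemma~\ref{basis}, $(\A_J/I)(C,-)\otimes_Rk_\omega$ is therefore a weight module. For the same reason, the localization of the $R$-bimodule $(\A_J/I)(C,C)$ at $(\omega,\omega)$ is finitely generated. It is nonzero because it contains the localization of $R/(I(C,C)\cap R)$. By Nakayama's lemma our module is nonzero.
\end{proof}

\subsection{}\label{chi}
A pair $(\eta,\omega)$ defines a configuration $y\in Y^n$. There is a matter or frame wall with $h(\eta,\phi)=0$ and $z_h(\omega)=0$ exactly when $y_a=y_b+\tau_\phi$ for some $a\ne b$, or, in the framed case, $y_a=o$ for some $a$. We call these conditions \emph{resonances}. Crossing any other wall is an isomorphism on $\omega$-weight spaces. Hence for a weight module $M$ the formula
\[
\chi(y,\phi)=\dim M(C)_\omega,\qquad (\eta,\phi)\in\overline C,
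\]
defines a symmetric, locally constant function on the nonresonant part of $Y^n\times J$. If $eM(C_0)=0$, then $\chi$ vanishes on lattice configurations at all levels in $(0,1)$.

\begin{lem}
{\rm(1)} Suppose that $\tau_\phi$ has order $>n$ for all $\phi\in J$. If $\chi$ vanishes at one level, then it vanishes at all levels.

{\rm(2)} Let $\phi$ be irrational. Suppose that $y_1=y_2$, that this point equals $y_3\pm\tau_\phi$ or $o$, and that there are no resonances besides the resulting two. Then the values of $\chi$ on the four sides of these two resonances satisfy the \emph{Serre relation}
\[
\chi_{++}-\chi_{+-}-\chi_{-+}+\chi_{--}=0 .
\]
\end{lem}

\begin{proof}
(1) We use the argument of \eqref{walls}. Suppose that the levels met by a nonresonant component have an endpoint $\phi$ in the interior of $J$. At that level there is a simple cycle of resonances which adds up to $m\tau_\phi=0$ with $1\le m\le n$. This is excluded, so every component meets every level. (An endpoint of $J$ that belongs to $J$ is treated in the same way.)

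(2) Moving along the stratum, we may assume that only three walls are present: two walls with forms $z_1,z_2$, and a root wall whose reflection $s$ interchanges them. The operator $\partial=(z_1-z_2)^{-1}(1-s)$ acts on $M_{++}$ and $M_{--}$. Consider the complementary idempotents $p=\partial z_1$ and $1-p=-z_2\partial$.

The element $p$ is a morphism in both directions between the chambers $+-$ and $--$. Likewise $1-p$ is a morphism in both directions between $+-$ and $++$. Hence
\[
M_{+-}\cong pM_{--}\oplus(1-p)M_{++}
\]
as $R^s$-modules. The nil-Hecke algebra of $s$ is a $2\times2$ matrix algebra over $R^s$, and $s\omega=\omega$. So on $\omega$-weight spaces each summand has half the dimension of the space containing it. Finally, $\chi_{+-}=\chi_{-+}$ by symmetry.
\end{proof}

\subsection{Strings}\label{strings}
Fix an irrational level and write $\tau=\tau_\phi$. Consider the graph with vertices $Y\sqcup\{\infty\}$, in which $z$ is joined to $z+\tau$ and, in the framed case, $\infty$ is joined to $o$. Let $E_z$ and $E_\infty$ be generators of the positive part of its Kac--Moody algebra over $\mathbb Q$.

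A generic small perturbation of a configuration $y$ determines a word in the $E_{y_a}$ and $E_\infty$. To get it, list the points in order of increasing displacement, giving $\infty$ displacement zero. By Lemma~\ref{chi}(2), $\chi$ defines a linear functional on the corresponding weight space of the enveloping algebra.

The $E_z$ generate a Lie algebra $\n$ of strictly triangular matrices. It has a basis of matrix units $E_S$, indexed by the \emph{strings} $S=(z,z+\tau,\dots,z+(l-1)\tau)$. If $S'$ begins where $S$ would continue, then $[E_S,E_{S'}]=E_{SS'}$. Strings that cannot be joined in either order commute.

Let $\mathcal F$ be the $\n$-module generated by $E_\infty$. It is graded, with $E_\infty$ in degree zero, and in the framed case it is a quotient of the basic representation of $\mathfrak{sl}_\infty$. On that representation, $p_r=\sum_{|S|=r}E_S$ acts as multiplication by the $r$th power sum on symmetric functions \cite[Chapter~14]{Ka}. Hence
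\begin{equation}\label{fock}
\mathcal F_{>0}=\sum_{r\ge1}p_r\mathcal F .
\end{equation}

Strings are in \emph{general position} if they and $o$ lie in distinct cosets of $\Z\tau$. For such strings, and a weight vector $f\in\mathcal F$, with $n$ points in all, put
\[
\mu(f;S_1,\dots,S_d)=\chi(fE_{S_1}\cdots E_{S_d}).
\]
Move one string $S$ in the positive direction. The value of $\mu$ is constant, except for jumps when $S$ passes another string $S'$ or the points of $f$. Each jump is the value of $\mu$ with that pair replaced by $[E_{S'},E_S]$ or by $[f,E_S]$, and so it involves fewer strings.

\begin{lem}
Suppose that, for every $f$, the function $\mu$ vanishes at one general point of each component of the space of strings $(S_1,\dots,S_d)$. Then $\chi=0$.
\end{lem}

\begin{proof}
By induction on $d$ all the jumps vanish, so $\mu$ vanishes identically. Now take $d=n$.
\end{proof}

\subsection{}\label{acyclic}
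\begin{lem}
Let $\Omega$ be a component of $Y^n$ such that the components of $Y$ occupied by the points contain no cycle under translation by $\tau$. If $\chi$ vanishes on the lattice configurations in $\Omega$, then it vanishes on $\Omega$.
\end{lem}

\begin{proof}
The occupied components form chains. Use $\tau$ to identify the components in each chain with one line or circle. Resonances then occur only where points coincide with each other or with $o$. On lines, we can spread a configuration far apart without changing its order, and then move it to the lattice.

On circles we show that $\chi$ is constant, treating one chain at a time. It depends only on a cyclic word, so it is a trace on the enveloping algebra. Let $\n$ and $\mathcal F$ now refer to this finite chain, with $\mathcal F$ trivial if the chain does not contain $o$. By symmetrization, $\chi$ corresponds to an $\n$-invariant polynomial function $P(x,f)$ on $\n\times\mathcal F$, which is linear in $f$ and has a fixed weight.

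The centralizer of the regular element $p_1$ contains all the $p_r$. So $P(p_1,-)$ kills $\mathcal F_{>0}$, by \eqref{fock}. Every regular $x$ is conjugate to $p_1$ under the Borel subgroup, so $P$ factors through $\mathcal F/\mathcal F_{>0}$. The unipotent orbit of a regular $x$ is $x+[\n,\n]$, so $P$ is a multiple of a monomial in the simple root coordinates. The possible $\chi$ therefore form a space of dimension at most one, and that space contains the constants.
\end{proof}

\section{Morita equivalences}\label{s-mor}

\subsection{}\label{full}
The following theorem is the central result of the paper.

\begin{thm}
If there is no singular level in $(0,1)$, then $A_\phi eA_\phi=A_\phi$ for all irrational $\phi\in(0,1)$.
\end{thm}

By Lemma~\ref{exist}, it suffices to prove that a weight module killed by $e$ has $\chi=0$. If no $\tau_\phi$ with $\phi\in\R$ has order $\le n$, then $n$ points cannot occupy a cycle of components, and Lemma~\ref{acyclic} applies.

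Otherwise we work over the maximal interval $J=(\phi_-,\phi_+)\supseteq(0,1)$ on which the order exceeds $n$. By Lemma~\ref{chi}(1), it is enough to treat one level very close to an endpoint. There we write $\chi$ locally as a combination of explicit functions. We show that the coefficients of short strings vanish, then those of long strings, and finally we deal with the framing.

\subsection{Windows}\label{windows}
Let $m_\pm\le n$ be the order of $\tau_{\phi_\pm}$ when $\phi_\pm$ is finite. The substitution $(\eta,\phi,\theta,q,t)\mapsto(-\eta,1-\phi,-\theta,q^{-1},qt)$ preserves the properties of $\chi$ that we use, and it interchanges the endpoints. So we may assume that $\phi_-$ is finite, and that $m_-\le m_+$ if both endpoints are finite. Put
\[
\sigma=\tau_{\phi_-},\qquad G=\Z\sigma,\qquad s_1=1-\phi_-\ge1 .
\]

\emph{Circles.} If $q$ has finite order, both endpoints are finite. The vectors $(m_\pm,m_\pm\phi_\pm)$ belong to the lattice $\{(m,r):q^rt^m=1\}$, and the triangle that they span with $0$ contains no other point of it. So they form a basis. Their sum has slope in $J$, so
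\begin{equation}\label{farey}
m_-+m_+>n .
\end{equation}
It also follows that the real numbers whose image lies in $G$ are the multiples of $L=m_+(\phi_+-\phi_-)$, and that $L=-m_+\sigma$ in $Y$.

\emph{Lines.} If $q$ has infinite order, then $\phi_+=\infty$. We put $m_+=n$ and $L=ns_1$.

In both cases $L\ge m_+s_1$. In each coset of $G+\R$ choose a point $z$ such that $z-o$ is a lattice point, taking $z=o$ in the coset of $o$. The \emph{labels} are the elements of the sets $z+G$ and $z-L+G$; for circles these two sets coincide. The \emph{windows} $g+(0,L)$, for $g$ a label, are disjoint. The point $g+u$ has \emph{label} $g$ and \emph{height} $u$. Lattice points have irrational height.

Take $\phi=\phi_-+s$, with $s>0$ irrational and very small, so that $\tau=\sigma+s$. Let $Z$ be the union of the windows with small neighbourhoods of their ends removed, these neighbourhoods being much larger than $s$. The only resonances in $Z$ are between points whose labels differ by $\sigma$ and whose heights differ by $s$.

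\subsection{The local expansion}\label{expand}
Write $[g,l]$ for the type of a string in $Z$ that has length $l$ and begins with label $g$. A \emph{type} $\pi$ is a monomial in these symbols of total length $n$. Let $\kappa(\pi)$ be the value of $\mu(E_\infty;-)$ on strings of type $\pi$ that are \emph{centred}. By this we mean that they are in general position and their midpoints have height $L/2$, up to an error much smaller than $s$.

For $y\in Z^n$, let $\chi_\pi(y)$ be the number of partitions of the points into chains of type $\pi$. Here a \emph{chain} of type $[g,l]$ is a sequence of points with labels $g,g+\sigma,\dots,g+(l-1)\sigma$, whose height increases by more than $s$ at each step. We claim that
\begin{equation}\label{expansion}
\chi=\sum_\pi\kappa(\pi)\chi_\pi\qquad\text{on }Z^n .
\end{equation}
Each $\chi_\pi$ satisfies the Serre relation, since a point of a chain has at most one predecessor and one successor. The function $\mu$ attached to $\chi_{\pi'}$ counts the partitions in which every given string is a consecutive part of a chain. Two centred strings cannot be put end to end in a chain. So on centred strings of type $\pi$ this function equals $1$ if $\pi'=\pi$, and $0$ otherwise. The proof of Lemma~\ref{strings}, carried out inside $Z$, now gives \eqref{expansion}.

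\subsection{}\label{short}
\begin{lem}
If all the strings of $\pi$ have length at most $m_+$, then $\kappa(\pi)=0$.
\end{lem}

\begin{proof}
Take a counterexample for which the sum of the squares of the lengths is least. For each factor $[g,l]$ of $\pi$, take the lattice point $z$ with label $g$ and height in $(0,1)$, and the points $z,z+\tau_1,\dots,z+(l-1)\tau_1$. Together these form a lattice configuration $y$. Its heights lie between $0$ and $1+(m_+-1)s_1\le L$. We have $\chi(y,\phi_-+s')=0$ for $s'$ slightly less than $s_1$.

Now contract all heights towards $L/2$, and multiply $s'$ by the same factor, until $s'$ becomes $s$. We check that no resonance is met. The equations $\hgt y_a-\hgt y_b=s'$ are unaffected by the contraction. The only other possible resonance has $y_a$ in the window following that of $y_b+\sigma$, and reads
\[
\hgt y_b+s'-\hgt y_a=L .
\]
For such a pair, the real number $L+\hgt y_a-\hgt y_b-s_1$ represents the lattice point $y_a-y_b-\tau_1$ at the start, so it is an integer. It exceeds $-1$, so it is nonnegative. Thus the left side of the displayed equation begins below $L$, and it stays below $L$.

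By \eqref{expansion} we get $\sum_{\pi'}\kappa(\pi')N_{\pi'}=0$, where $N_{\pi'}$ counts the partitions of $y$ into chains of type $\pi'$ with steps at least $s_1$. Divide the heights into layers $((j-1)s_1,js_1)$. A chain has at most one point in each layer, and each string of length $l$ in our construction occupies the first $l$ layers. If $N_{\pi'}\ne0$, counting the points in the first $j$ layers gives
\[
\sum_{l\in\pi}\min(l,j)\le\sum_{l\in\pi'}\min(l,j)\qquad\text{for all }j,
\]
where the sums are over the lengths of the strings. So the lengths of $\pi'$ are dominated by those of $\pi$.

If also $\kappa(\pi')\ne0$, minimality shows that the lengths agree. Each chain of length $l$ then occupies the first $l$ layers. The labels in the $j$th layer determine the initial labels of the chains of length at least $j$, so $\pi'=\pi$. Hence $\kappa(\pi)N_\pi=0$, although $N_\pi>0$. This is a contradiction.
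\end{proof}

\subsection{}\label{long}
\begin{lem}
We have $\kappa(\pi)=0$ for every type $\pi$.
\end{lem}

\begin{proof}
Only circles need to be considered. Extend $\kappa$ linearly. For a label $g$, let $I_g$ be the arc of length $L$ from $g+L/2$ to $g-m_+\sigma+L/2$. Move a single point along $I_g$, keeping some centred strings fixed. In the first half of the arc it may join the end of a string, and in the second half it may join the beginning of one.

A string formed in this way is $s/2$ off centre. It can be centred with no further jumps, because joining two strings requires their midpoints to be at least $s$ apart. So define a derivation $D_g$ and an operator $\Theta_g$ by
\[
D_g[g',l]=\delta_{g,\,g'+l\sigma}\,[g',l+1]-\delta_{g-m_+\sigma,\,g'-\sigma}\,[g'-\sigma,l+1],\qquad
\Theta_g=[g-m_+\sigma,1]-[g,1]-D_g .
\]
Adding up the jumps gives $\kappa(\Theta_gP)=0$ for every monomial $P$ of total length $n-1$, unless we are in the framed case and $o\in I_g$.

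In that case we get $\kappa(\Theta_gP)=\mu([E_\infty,E_o];P)$ instead. If $m_-\ge2$, then $o\pm\tau\notin I_g$. So when a second point moves along $I_g$, its only jump from passing $[E_\infty,E_o]$ involves $[[E_\infty,E_o],E_o]=0$. Thus $\kappa(\Theta_g^2P)=0$ for every $P$ of total length $n-2$.

Now suppose that $\kappa(\pi)\ne0$, with the greatest length $l$ in $\pi$ as small as possible. Write $\pi=[g_1,l]P$. By Lemma~\ref{short} and \eqref{farey},
\[
m_+<l<m_++m_- .
\]
Hence $m_-\ge2$ and $(l-m_+)\sigma\ne0$, and the strings of $P$ have length at most $m_--2$. Put $g=g_1+(l-1)\sigma$ and $g'=g_1+m_+\sigma$. Modulo types whose lengths are all less than $l$, on which $\kappa$ vanishes, we have
\[
\Theta_g\big([g_1,l-1]P\big)=-\pi,\qquad \Theta_{g'}\big([g_1+\sigma,l-1]P\big)=\pi .
\]
This gives $\kappa(\pi)=0$ unless both $I_g$ and $I_{g'}$ contain $o$. In that case $g=g'$, and modulo the same types $\Theta_g^2([g_1+\sigma,l-2]P)=-2\pi$. So again $\kappa(\pi)=0$.
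\end{proof}

\subsection{Completion of the proof of Theorem~\ref{full}}
By \eqref{expansion} and Lemma~\ref{long}, $\chi$ vanishes on $Z^n$. We show by induction on the degree of $f\in\mathcal F$ that $\mu(f;S_1,\dots,S_d)=0$ for strings in $Z$. At each step we shrink $Z$ by $ns$ at the ends of the windows.

Assume this for $f$, and fix $r\ge1$. For $g\in o+G$, move a further string of length $r$ so that its first point goes from $g-L/2$ to $g+L/2$. By induction, $\mu$ vanishes at both ends of this motion, and so do the jumps caused by the $S_i$. The remaining jumps, summed over $g$, add up to $\mu([f,p_r];S_1,\dots,S_d)$. So this value is zero, and \eqref{fock} completes the induction.

Every component of the space of strings has a general point in $Z$. Hence $\chi=0$ by Lemma~\ref{strings}. \qed

\subsection{}\label{crossing}
\begin{prop}
Let $\phi_0$ be a critical level.

{\rm(1)} If $\phi_0$ is singular, then the crossing of $\phi_0$ is not Morita.

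{\rm(2)} If there is no singular level in $[\phi_0,\phi_0+1)$, then the crossing of $\phi_0$ is Morita.
\end{prop}

\begin{proof}
Keep the notation of \eqref{common}. If $\tau_{\phi_0}$ has order $>n$, then a weight module over $\A_{[\phi,\phi']}$ killed by $\varepsilon$ is zero, by Lemma~\ref{chi}(1). So the crossing is Morita, by Lemma~\ref{exist}.

Suppose that $\tau_{\phi_0}=0$. After a shift of level, $\phi_0=0$ and $t=1$. If $n!\ne0$, then $e\in A'\varepsilon A'$ by \eqref{H}, and Theorem~\ref{full} gives (2). If $n!=0$, consider the polynomial module. By \eqref{viaX},
\[
e\A(X,C_0)\cdot R=\partial_0(\delta R)=\Big(\sum_{w\in W}w\Big)R .
\]
These functions vanish when $x_1=\dots=x_n$, whereas $e\cdot1=1$. So $e\notin A'\varepsilon A'$.

Finally, suppose that $\tau_{\phi_0}$ has order $m$ with $2\le m\le n$. Choose $(\eta,\omega)$ with $y_{a+1}=y_a+\tau_{\phi_0}$ for $a\in\Z/m$, and with the remaining $\omega_a$ in distinct new cosets of $q^\Z$. The corresponding matter walls $h_1,\dots,h_m$ have $z_{h_a}(\omega)=0$, and $\sum h_a=m(\phi_0-\phi)$ as functions. So the region $\Delta$ where all $h_a<0$ lies above level $\phi_0$. Take $\phi'$ close to $\phi_0$. Since $y_1,\dots,y_m$ are distinct, no root wall with $z_h(\omega)=0$ meets $\Delta$ at level $\phi'$.

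Call the pairs $(wE,w\omega)$ \emph{marked}, where $w\in\hW$ and $E\subset\Delta$ meets level $\phi'$. Let $P(E)\subset R$ be the ideal of functions vanishing at every $\omega'$ for which $(E,\omega')$ is marked. Then $P$ is an $A'$-submodule of the polynomial module. Indeed, entering $\Delta$ multiplies by a form that vanishes at $\omega$. Crossing a root wall inside $\Delta$ involves only values at marked pairs, and divides by a form that does not vanish at $\omega$. The quotient $R/P$ is nonzero and is killed by $\varepsilon$.
\end{proof}

\section{The main theorem}\label{s-main}

\subsection{}\label{tails}
Fix an irrational $\phi\in(0,1)$, and put $\tB_{ij}=A_{\phi+i,\phi+j}$. Then $B=e\tB e$. We first show that $B$ and $\tB$ have the same quotient category, even when $e$ is not full at any level.

\begin{prop}
Let $C,E$ meet level $\phi$. Then, for $i\gg0$,
\[
\A(C,E^{(i)})=\sum_{0\le j\le i}\A(C_j,E^{(i)})\,\A(C,C_j).
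\]
\end{prop}

\begin{proof}
We may extend scalars. If $q$ has infinite order there is at most one singular level, so this follows from Theorem~\ref{full} with $q^it$ in place of $t$. Assume that $q$ has finite order. Write $I$ for the right side, and for its conjugates under $\hW$.

\emph{Step 1: a limiting direction.} Fix generic points $p\in C$ and $p'\in E$ of level $\phi$. For $y$ in the orbit of $p'$ under $\hW\times\Z$, let $\psi_y$ be the operator of the segment from $p$ to $y$. Let $|y-p|$ be the Euclidean length of the $\R^n$-component, which is how we now measure closeness. A folded segment ends strictly closer to $p$. So by Lemma~\ref{basis}, an element that occurs only at points closer than $y$ is a combination of conjugates of the $\psi_{y'}$ with $y'$ closer than $y$.

If the proposition fails, then at infinitely many levels we can choose a closest $y$ with $\psi_y\notin I$. Pass to a subsequence $y_\nu=y_1+v_\nu$, with $v_\nu\in2\Z^{n+1}$, such that the linear part of each wall either vanishes on all the $v_\nu$ or tends to $\pm\infty$ on them. Call the wall \emph{slow} or \emph{fast} accordingly. The slow roots generate a Young subgroup $W_0$, which fixes the $v_\nu$.

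\emph{Step 2: the slow category.} Define $\A^0$ as in \eqref{catdef}, using only the slow walls and the group $W_0\ltimes\Z^n$. Its chambers are invariant under $\R v_\nu$, so they all meet level $\phi$, and they form finitely many orbits. The arguments of Section~\ref{s-dim} apply to $\A^0$ with $Y\times\Z$ in place of $Y$. For this, fix a large $\nu$, and attach to the $a$th point the $a$th coordinate of $v_\nu$, to $\tau$ the level of $v_\nu$, and to $o$ the integer $0$.

There are now no cycles. By Lemmas~\ref{exist} and~\ref{acyclic}, the chamber containing $C_0$ generates $\A^0$ as an ideal. Hence the operator in $\A^0$ of the segment from $p$ to $y_1$ is a finite sum $\sum u\psi^0_\gamma$. Here each $\gamma$ is a piecewise linear path from $p$ to $u^{-1}y_1$, with elements of $R$ inserted along it, and $\gamma(\frac12)$ lies in a conjugate of $C_0$. We may take each $u$ in the affine Weyl group of $W_0$, since $\A^0$ is graded by the quotient of $W_0\ltimes\Z^n$ by that subgroup.

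\emph{Step 3: lifting the identity.} Put $\gamma_\nu(r)=\gamma(r)+rv_\nu$, perturbing $\gamma$ to make these paths generic, and consider
\[
\Xi=\psi_{y_\nu}-\sum u\psi_{\gamma_\nu}.
\]
The sum lies in $I$, because $v_\nu/2$ is integral. Expand $\Xi$ by \eqref{fold}. For large $\nu$, every fast wall function is monotone along a path that is folded only in slow walls. The fast walls therefore contribute a factor that depends only on the endpoint of that path. By Step 2, all such terms cancel.

It remains to show that a path $\beta$ with a fast fold ends closer to $p$ than $y_\nu$ does. For then $\Xi\in I$, and so $\psi_{y_\nu}\in I$, a contradiction.

\emph{Step 4: the estimate.} Drop the level coordinate, and order the other coordinates so that $v=v_\nu$ is weakly decreasing. Let $\dot\gamma^+$ be the velocity of $\gamma$, sorted decreasingly within the blocks of $W_0$, and put $b=\int_0^1\dot\gamma^+$. The velocity of $\beta$ is a permutation of the decreasing vector $v+\dot\gamma^+$. So the decreasing rearrangement of $\beta(1)-p$ has the form
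\[
z=v+b-\sum n_a\alpha_a,\qquad n_a\ge0,
\]
where the $\alpha_a$ are the simple roots. As $\beta$ has a fast fold, these permutations do not all lie in one coset of $W_0$. Hence $n_a>0$ for some fast $\alpha_a$. This $n_a$ lies in a finite set of classes modulo $\Z$ that is independent of $\nu$, so it is bounded away from zero. Now
\[
|z|^2\le(z,v+b)\le|v+b|^2-n_a(\alpha_a,v+b).
\]
The vectors $b$ and $y_1-p$ have the same block sums, so $|v+b|^2-|y_\nu-p|^2$ is independent of $\nu$. Since $(\alpha_a,v)\to\infty$, we get $|z|<|y_\nu-p|$ for large $\nu$.
\end{proof}

\subsection{}\label{derived}
By Lemma~\ref{zalg}(2), both $B$ and $\tB$ are noetherian, and $M\mapsto eM$ is a quotient functor between their categories of noetherian graded modules. Proposition~\ref{tails}, applied to a tail of $M$, shows that $M$ is bounded whenever $eM$ is bounded. So we may identify $\tB\lqgr$ with $B\lqgr$. For irrational $\psi$ define
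\[
\Phi_\psi:D^b(A_\psi\lmod)\to D^b(B\lqgr),\qquad \Phi_\psi(N)=\bigoplus_{i\gg0}A_{\phi+i,\psi}\otimes^LN .
\]
By Proposition~\ref{tilt}(1), this functor preserves boundedness, and $\Phi_\psi=\Phi_{\psi'}\circ(A_{\psi'\psi}\otimes^L-)$ for $\psi\le\psi'$. Also $\OO_j=\Phi_\psi(A_\psi e)$ for $\psi\in(j,j+1)$.

\begin{thm}
For all parameters, each $\Phi_\psi$ is an equivalence.
\end{thm}

\begin{proof}
Let $M$ be a bounded complex of noetherian graded $\tB$-modules. We claim that $\tB_{j+1,j}\otimes^LM_j\to M_{j+1}$ is an isomorphism for $j\gg0$. This holds for a finitely generated projective module, by Proposition~\ref{tilt}(1). The Tor-dimensions are at most $n$, so only finitely many terms of a projective resolution of $M$ matter, and the claim follows. Thus $M\cong\Phi_{\phi+j}(M_j)$ in the quotient for $j\gg0$. By Proposition~\ref{tilt}(2), $\Phi_\psi$ is essentially surjective.

Morphisms in the quotient category are the direct limit of morphisms from the tails in degrees $\ge j$. For large $j$, the tail of $\Phi_\psi N$ is induced from its component of degree $j$. Therefore
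\begin{equation}\label{homs}
\Hom(\Phi_\psi N,M)=\varinjlim_j\Hom_{D^b(A_{\phi+j}\lmod)}(A_{\phi+j,\psi}\otimes^LN,\,M_j).
\end{equation}
Taking $M=\Phi_\psi N'$ and using Proposition~\ref{tilt}(2) again shows that $\Phi_\psi$ is fully faithful.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Part (1) was proved in Section~\ref{s-cat}. For (2), take $A=A_\psi$ for any irrational $\psi\in(0,1)$, and apply Theorem~\ref{derived}. Since $\OO_0=\Phi_\psi(Ae)$, the functor $R\Gamma$ becomes $M\mapsto eM$.

(4) By (2), $R\Gamma$ is an equivalence if and only if $AeA=A$. Theorem~\ref{full} gives this equality when there is no singular level in $(0,1)$. If $\phi_0\in(0,1)$ is singular, take $\psi$ just above $\phi_0$. The chamber $C_0$ meets level $\phi_0$, so $AeA\subseteq A\varepsilon A$. The latter ideal is proper by Proposition~\ref{crossing}(1).

(3) Suppose that there is no singular level $\ge1$, and take $\psi$ just below $1$. All crossings above $\psi$ are Morita, by Proposition~\ref{crossing}(2). So $\Phi_\psi$ is an equivalence of abelian categories, and $\Gamma$ is exact.

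Conversely, suppose that $\Gamma$ is exact and that there is a singular level $\ge1$. Assume first that there is none in $(0,1)$. Then $\Gamma$ is an equivalence by (4), so its left adjoint kills no nonzero module. That adjoint is $H^0\Phi_\psi$ composed with the Morita equivalence between $U$ and $A$. By Proposition~\ref{crossing}(1), there is a first crossing above $\psi$ that is not Morita. By Lemma~\ref{common} it kills a nonzero module, which is a contradiction.

Assume next that there is also a singular level in $(0,1)$. Then $\tau_\phi$ is torsion for two values of $\phi$, so $q$ has finite order $\ell$. Both $B$ and the set of singular levels are periodic with period $\ell$. As $\OO_0$ is projective, so is $\OO_j$ whenever $\ell\mid j$. By Lemma~\ref{zalg}(1), every object of $B\lqgr$ is a quotient of a finite sum of these objects.

By \eqref{homs} and Proposition~\ref{tilt}(1), the generator $\Phi_\psi(A)$ of the derived category has $\Ext^i(\Phi_\psi(A),-)=0$ on $B\lqgr$ for $i>n$. So it has a finite resolution by summands of such sums. Hence, for some $j_0$, no nonzero complex is right orthogonal to all the $\OO_j$ with $\ell\mid j$ and $j\le j_0$.

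Choose a singular level $\phi_0>j_0+1$, a level $\phi'$ just above it, and $N'$ as in Lemma~\ref{common}. For the values of $j$ just mentioned,
\[
\Ext^i(\OO_j,\Phi_{\phi'}N')=\Ext^i_{A_{\phi'}}(A_{\phi',\phi+j}\,e,\,N').
\]
The left side vanishes for $i>0$, because $\OO_j$ is projective and $\Phi_{\phi'}N'$ lies in degrees $\le0$. The right side vanishes for $i\le0$, by the choice of $N'$. Thus $\Phi_{\phi'}N'=0$, contradicting Theorem~\ref{derived}.

(5) The functor $\Gamma$ is an equivalence if and only if it is exact and $R\Gamma$ is an equivalence. So (5) follows from (3) and (4). \qed

\end{document}
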